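\documentclass{llncs}
\usepackage{amsmath,amssymb}
\usepackage{algorithm}
\usepackage{algpseudocode}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\hn}{\hat{n}}
\newcommand{\hV}{\hat{V}}

\begin{document}

\title{Nearly Optimal Quantum Dynamic Programming\\ for DAGs of Bounded Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}
\maketitle

\begin{abstract}
We study dynamic programming with AND, OR, NAND, MIN and MAX transitions on a directed acyclic graph (DAG) given by adjacency lists. For $m$ edges and $\hn$ non-sink vertices, the quantum algorithm of Khadiev and Safina makes $O(\sqrt{\hn m}\log\hn)$ queries. We improve this polynomially at every fixed depth $d\ge2$, to $\tO(\sqrt m\,\hn^{1/2-2^{1-d}})$ queries. For every $\varepsilon>0$, the new bound is optimal up to a factor $\hn^{\varepsilon}$ and logarithms when $m\ge\hn^{3/2}$ or $d\le3$. The lower bound rests on a quadratic-size DNF with almost linear quantum query complexity. It also shows that the exponent $1-2^{-d}$ of Bun, Kothari and Thaler for linear-size depth-$d$ circuits is optimal for every $d$. The algorithm applies to weighted shortest and longest paths with a bounded number of edges.
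\end{abstract}

\section{Introduction}

Quantum search \cite{g96} and minimum finding \cite{dh96} speed up one transition of a dynamic program quadratically. We ask how much more can be gained by treating the transitions together.

A dynamic program is described by a DAG. The value of a sink is given, the value of any other vertex is the AND, OR, NAND, MIN or MAX of the values of its out-neighbors, and we want the value of one vertex $s$. The \emph{depth} is the largest number of edges on a path from $s$. A deterministic algorithm may have to read all $m$ edges. Khadiev and Safina \cite{ks22} process the $\hn$ non-sink vertices one at a time with $O(\sqrt{\hn m}\log\hn)$ quantum queries in total. In their bounds the depth affects only the logarithmic factor.

Better bounds are known in two special settings. The first is a Boolean circuit that is known in advance. Extending work of Childs, Kimmel and Kothari \cite{ckk12}, Bun, Kothari and Thaler \cite{bkt21} evaluate depth-$d$ circuits with $n$ inputs and $O(n)$ gates using $\tO(n^{1-2^{-d}})$ queries to the inputs. Their algorithm inspects the whole circuit, which takes $m$ queries in the adjacency list model. The lower bounds in these papers are $n^{1-2^{-\Omega(d)}}$, and $\widetilde\Omega(n^{5/9})$ for $d=2$. The second setting is the detection of an unweighted directed path with $k$ edges in an adjacency matrix. For it, Cornelissen, Gilani and Patro \cite{cgp26} use $\tO(n^{3/2-\Omega(c^{-k})})$ queries, where $c\approx1.33$. That problem has neither weights nor alternation of MIN and MAX.

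We obtain a polynomial speed-up for the general problem, in which the graph is unknown and the values come from any ordered set. For every fixed depth $d\ge2$ our algorithm makes
\[
\tO\bigl(\sqrt m\,\hn^{1/2-2^{1-d}}\bigr)
\]
queries (Theorem~\ref{th:upper}). For dense graphs on $n$ vertices and $d=3,4,5$, this replaces $n^{3/2}$ by $n^{5/4}$, $n^{11/8}$ and $n^{23/16}$. The algorithm evaluates a small random sample of vertices. Afterwards it can evaluate any other vertex while recursing along few of its edges on average.

We prove that the exponent is optimal for every $d$ when $m\ge\hn^{3/2}$, and for all $m\ge\hn$ when $d\le3$ (Theorem~\ref{th:lower}). For $d\ge4$ and sparser graphs, our lower bound has $2^{-\lceil d/2\rceil}$ in place of $2^{1-d}$, and we leave this gap open. For unrestricted depth, we record that known tools remove the logarithm from the bound of \cite{ks22} and give $\Theta(\sqrt{\hn m})$ (Proposition~\ref{pr:any}).

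The main step of the lower bound is a DNF with $K$ variables, size $K^2$ and query complexity $\Omega(K^{1-\varepsilon})$ (Theorem~\ref{th:dnf}). Bun, Kothari and Thaler identified a hard DNF of quadratic size as the missing ingredient for tight circuit bounds. They also conjectured that some linear-size DNF needs $\Omega(n^{3/4})$ queries. Corollary~\ref{cr:lc} proves this conjecture, and its analogue at every depth, up to a factor $n^\varepsilon$.

Section~\ref{sec:prel} gives the definitions and Section~\ref{sec:min} the quantum subroutines. Section~\ref{sec:alg} contains the algorithm. Section~\ref{sec:lower} proves the lower bounds, and Section~\ref{sec:paths} treats path problems.

\section{Preliminaries}\label{sec:prel}

Let $G=(V,E)$ be a DAG without parallel edges. Let $\hV$ be its set of non-sinks, $\hn=|\hV|$ and $m=|E|$. An edge $e=(v,u)$ has \emph{tail} $v$ and \emph{head} $u$, and $\deg v$ is the out-degree of $v$.

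Values lie in a finite totally ordered set $\Sigma$. No query bound below depends on its size. Each edge has a map $\phi_e:\Sigma\to\Sigma$ that is non-decreasing or non-increasing. Each $v\in\hV$ has an operation $h_v\in\{\min,\max\}$. Each sink $u$ has a given value $f(u)$, and
\[
f(v)=h_v\{\phi_e(f(u)) : e=(v,u)\in E\}\qquad(v\in\hV).
\]
The \emph{DP problem} is to compute $f(s)$. Identity maps give the MIN and MAX transitions of \cite{ks22}. Identity and negation on $\{0,1\}$ give AND, OR, NAND and NOT.

We write $\tO$ to hide powers of $\log m$. ``With high probability'' means with failure probability at most $m^{-c}$, for a constant $c$ of our choice.

\subsection{Quantum query model}

We use the adjacency list model of \cite{dhhm06,ks22}, in which the out-degrees are known. A query to $(v,j)$ returns $h_v$ and the head and map of the $j$-th edge of $v$. A query to a sink returns its value. No topological order is given. We write $Q(g)$ for bounded-error quantum query complexity, and we use the following results.

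\begin{itemize}
\item \emph{Minima of all types} \cite{dh96,dhhm06}. Suppose each of $N$ items has a value and one of $k$ types, both available through $O(1)$ queries. A minimum item of every type that occurs can be found with $O(\sqrt{kN}\log(1/\delta))$ queries and error $\delta$.
\item \emph{Adversary bound} \cite{hls07}. Let $\Gamma\ne0$ be a real matrix with rows indexed by $x\in g^{-1}(1)$ and columns by $y\in g^{-1}(0)$. Obtain $\Gamma_j$ by zeroing the entries with $x_j=y_j$. Then $Q(g)=\Omega(\|\Gamma\|/\max_j\|\Gamma_j\|)$.
\item \emph{Composition} \cite{hls07,r11}. For Boolean functions composed on disjoint sets of variables, $Q(g\circ g')=\Theta(Q(g)Q(g'))$. The AND and the OR of $N$ bits have complexity $\Theta(\sqrt N)$.
\end{itemize}

\section{Quantum Minimum Search with Unknown Costs}\label{sec:min}

Different vertices will have very different evaluation costs, and the algorithm will not know them. We need a form of variable-time search \cite{a10} that can be nested in itself. The test below uses the nested amplification of Ambainis, Kokainis and Vihrovs \cite{akv23}. We give a proof because the output must stay reliable when the budget is too small.

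\begin{definition}
A \emph{budgeted procedure} for values $y_1,\dots,y_N$, with \emph{costs} $c_i\ge1$ and \emph{overhead} $\kappa\ge1$, is a quantum algorithm $A(i,b)$ with the following properties. For every budget $b\ge1$ it makes at most $\kappa\sqrt b$ queries, and it gives a valid answer with probability at least $9/10$. The answer $y_i$ is always valid, the answer $\bot$ is valid if $b<c_i$, and no other answer is valid.
\end{definition}

The error drops to $\delta$ if we run $O(\log(1/\delta))$ copies and return the answer given by more than half of them, or $\bot$ if there is none. The resulting unitary is within $O(\sqrt\delta)$ in operator norm of one whose answers are always valid. Our algorithms make polynomially many calls, so at the price of a factor $O(\log m)$ we may assume that all answers are valid. Trying $b=1,2,4,\dots$ then yields $y_i$ after $\tO(\kappa\sqrt{c_i})$ queries. We call this \emph{doubling}.

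In the next two lemmas $A$ is such a procedure, $N\le m$, and $C=\sum_ic_i$ is polynomial in $m$.

\begin{lemma}\label{lm:min}
There is a budgeted procedure for $\min_iy_i$ with cost $C$ and overhead $\tO(\kappa)$. The same holds for the maximum.
\end{lemma}
\begin{proof}
Let $b$ be the budget. If $b<N$, return $\bot$. Otherwise, for a set $I\subseteq[N]$ and a value $z$, call $i\in I$ \emph{marked} if $y_i<z$. We first build a test that, with high probability,
\begin{itemize}
\item accepts if no item is marked and $b\ge C$;
\item rejects if some item is marked, whether or not $b\ge C$.
\end{itemize}

Put $r=\lceil\log_9N\rceil$, $\lambda=16(r+1)$ and $b_j=\lambda9^{j-r}b\ge1$ for $0\le j\le r$. A branch of the computation is \emph{alive} if its index $i$ lies in $I$ and every answer of $A$ so far is $\bot$ or less than $z$. The algorithm $B_0$ prepares the uniform superposition of $i\in[9^r]$ and runs $A(i,b_0)$ if $i\in I$. The algorithm $B_j$ applies one round of amplitude amplification \cite{bhmt02} to the alive part of $B_{j-1}$, and then runs $A(i,b_j)$ on fresh registers. It uses $B_{j-1}$ or its inverse three times. By induction it makes at most $(j+1)\kappa\sqrt{b_j}=\tO(\kappa\sqrt b)$ queries.

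Let $a_j$ be the probability that $B_j$ ends alive. Amplifying $B_j$ multiplies its alive component by $3-4a_j$. Therefore
\[
a_j=9^{-r}s_j\prod_{t<j}(3-4a_t)^2,
\]
where $s_j$ is the sum, over $i\in I$, of the probability that $i$ stays alive through independent runs $A(i,b_0),\dots,A(i,b_j)$.

Suppose no item is marked and $b\ge C$. Only items with $c_i>b_j$ can stay alive, so $s_j\le C/b_j\le9^{r-j}/\lambda$. Since $|3-4a_t|\le3$, every $a_j$ is at most $1/\lambda$.

Suppose some item is marked. It always stays alive, so $s_r\ge1$. If all $a_j$ were below $2/\lambda$, we would get $a_r\ge(1-8/(3\lambda))^{2r}\ge2/3$, a contradiction. So some $a_j$ is at least $2/\lambda$. The test separates the two cases by sampling each $B_j$ polylogarithmically many times.

To find the minimum, order the items at random and let $z$ be the answer of $A$, with budget $b$, on the first item. Repeat the following at most $100(1+\ln N)$ times. Run the test with $I=[N]$, and return $z$ if it accepts. Otherwise locate the first marked item $i$ by binary search, running the test on prefixes, and set $z=A(i,b)$. Return $\bot$ if some $z$ is $\bot$ or the repetitions run out.

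A returned value $z$ equals some $y_i$ and has passed the test, so it is the minimum for any $b$. If $b\ge C$, all tests are correct and $z$ runs through the strict prefix minima of a random order. Their expected number is at most $1+\ln N$. So the repetitions run out with probability at most $1/100$. \qed
\end{proof}

\begin{lemma}\label{lm:list}
Suppose the $y_i$ are bits and at most $k$ of them are ones, where $1\le k\le N$ is known. With high probability, all the ones can be found with $\tO(\kappa\sqrt{kC})$ queries.
\end{lemma}
\begin{proof}
Distribute the items randomly among $k$ groups, of total costs $C_1,\dots,C_k$. With high probability each group has $O(\log m)$ ones. Give item $i$ the value $i$ if $y_i=1$ and it has not been found yet, and the value $\infty$ otherwise. In each group, repeatedly find the minimum by Lemma~\ref{lm:min} and doubling, until it is $\infty$. This takes $\tO(\kappa\sum_j\sqrt{C_j})=\tO(\kappa\sqrt{kC})$ queries, by the Cauchy--Schwarz inequality. \qed
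\end{proof}

\section{Quantum Dynamic Programming Algorithm for DAGs of Bounded Depth}\label{sec:alg}

For a sink $u$, put $f_t(u)=f(u)$ for all $t\ge0$. For $v\in\hV$, put $f_0(v)=\max\Sigma$ and
\[
f_t(v)=h_v\{\phi_e(f_{t-1}(u)):e=(v,u)\in E\}.
\]
If the depth is at most $d$, then $f_d(s)=f(s)$. We build budgeted procedures for $f_1,f_2,\dots$ in turn.

The plan of spending queries on pruning edges before evaluating comes from \cite{ckk12,bkt21}. Here the edges cannot be inspected and the values are not Boolean. We therefore prune implicitly, by random sampling in the spirit of Clarkson \cite{c95}. Sampled rows and variable-time search are also combined in the algorithm of \cite{glz26} for Boolean matrix product verification.

\subsection{Sampling of vertices}

Fix $t$ and a parameter $p\in[1/\hn,1]$, and write $x_u=f_{t-1}(u)$. For a vertex $v$, \emph{better} means smaller if $h_v=\min$ and larger if $h_v=\max$. An extra symbol $*$ is worse than every value.

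Let $\ell=\lceil\log_2\hn\rceil+1$. Sinks have \emph{level} $0$. Each non-sink independently gets a level in $\{1,\dots,\ell\}$, which is at most $i$ with probability $2^{i-\ell}$. The level of an edge is the level of its head. Let $\theta_i(v)$ be the best of the values $\phi_e(x_u)$ over the edges $e=(v,u)$ of level at most $i$, or $*$ if there is no such edge. Thus $\theta_\ell(v)=f_t(v)$.

For an edge $e=(v,u)$ of level $i\ge1$, define
\[
I_e=\{a\in\Sigma:\ \phi_e(a)\text{ is strictly better for $v$ than }\theta_{i-1}(v)\}.
\]
Since $\phi_e$ is monotone, $I_e$ is an initial or a final segment of $\Sigma$. Call $e$ a \emph{left} edge if $I_e$ is an initial segment, and a \emph{right} edge otherwise. Call $e$ \emph{improving} if $x_u\in I_e$. Only improving edges matter in passing from $\theta_{i-1}(v)$ to $\theta_i(v)$.

Independently of the levels, put each non-sink into a set $R$ with probability $p$. Redraw $R$ until $|R|\le4p\hn$ and $m_R:=\sum_{v\in R}\deg v\le4pm$. By Markov's inequality, a draw succeeds with probability at least $1/2$. For $u\in\hV$, define
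\[
J_u=\bigcup\{I_e:e=(v,u)\in E,\ v\in R\},\qquad H=\{u\in\hV:x_u\in J_u\}.
\]
An edge $e=(v,u)$ of positive level is \emph{uncovered} if $I_e\not\subseteq J_u$.

\begin{lemma}\label{lm:sample}
Every improving edge is uncovered or has its head in $H$. With high probability, $|H|=O(p\hn\log^2m)$ and every vertex is the head of $O(p^{-1}\log m)$ uncovered edges.
\end{lemma}
\begin{proof}
If $e=(v,u)$ is improving and not uncovered, then $x_u\in I_e\subseteq J_u$. This proves the first claim.

At most one vertex has level $1$ in expectation, so $O(\log m)$ vertices do with high probability. Now fix $v$ and $i\ge2$, and condition on the set of non-sinks of level at most $i$. Each of them has level exactly $i$ with probability $1/2$, independently. Sort the edges from $v$ into this set from the best value $\phi_e(x_u)$ to the worst. An improving edge of level $i$ precedes all edges of smaller level. So there are at least $k$ such edges with probability at most $2^{-k}$. By a union bound, every vertex is the tail of $O(\log^2m)$ improving edges with high probability. Each vertex of $H$ is the head of an improving edge with tail in $R$, which bounds $|H|$.

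Finally, fix the levels. This fixes all the sets $I_e$, since they do not depend on $R$. The sets $I_e$ of the left edges into a vertex $u$ form a chain. Sort these edges from the largest set to the smallest. An uncovered edge must precede every edge with tail in $R$. The tails are distinct, so at least $k$ of these edges are uncovered with probability at most $2(1-p)^k$, where the factor $2$ accounts for redrawing. The same holds for right edges, and a union bound finishes the proof. \qed
\end{proof}

\subsection{Processing of one layer}

Suppose $A$ is a budgeted procedure for the values $x_u$, $u\in\hV$. Algorithm~\ref{alg:prep} computes classical tables. Algorithm~\ref{alg:eval} uses them, and is run coherently when it is called as a subroutine.

\begin{algorithm}[ht]
\caption{$\textsc{Prepare}(A,p)$}\label{alg:prep}
\begin{algorithmic}[1]
\State Draw the levels and $R$. Compute $\theta_0(v)$ for all $v\in R$.
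\For{$i=1,\dots,\ell$}
\State Compute and store $J_u$ for all $u$ of level $i$.
\State Find all $u\in H$ of level $i$, and store their values $x_u$.
\State Compute $\theta_i(v)$ for all $v\in R$ from $\theta_{i-1}(v)$ and the stored values.
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{$\textsc{Evaluate}(v,b)$}\label{alg:eval}
\begin{algorithmic}[1]
\State $\theta\gets*$
\For{$i=0,\dots,\ell$}
\State For $e=(v,u)$, let $y_e$ denote $\phi_e(x_u)$ if $e$ has level $i$ and ($i=0$, or $u\in H$, or $e$ is uncovered). Let $y_e$ denote $*$ otherwise.
\State $z\gets$ the best $y_e$, computed by Lemma~\ref{lm:min} with budget $b$.
\State If $z=\bot$, return $\bot$. Otherwise replace $\theta$ by the better of $\theta$ and $z$.
\EndFor
\State \Return $\theta$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lm:layer}
Let $A$ have overhead $\kappa$ and costs $c(u)$ with sum $M\le m^{O(1)}$. With high probability, \textsc{Prepare} makes $\tO(\kappa\sqrt{p\hn(m+M)})$ queries, and \textsc{Evaluate} is then a budgeted procedure for $f_t$ on $\hV$ with overhead $\tO(\kappa)$ and total cost at most $m+O(Mp^{-1}\log m)$.
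\end{lemma}
\begin{proof}
Assume the bounds of Lemma~\ref{lm:sample}, and consider iteration $i$ of \textsc{Prepare}. The values $\theta_{i-1}(v)$ are known for $v\in R$. So one query to an edge $e$ of level $i$ with tail in $R$ determines $I_e$. Give such an edge the type (head, left or right) and the value $-|I_e|$. Give all other edges leaving $R$ one dummy type. The minima of all types determine the sets $J_u$. Hence line~3 takes $\tO(\sqrt{\hn m_R})=\tO(\sqrt{p\hn m})$ queries.

In line~4, the procedure $A$ decides whether $x_u\in J_u$. Lemma~\ref{lm:list} finds these vertices with $\tO(\kappa\sqrt{p\hn M})$ queries. Their values are obtained by doubling within the same bound, because $\sum_{u\in H}\sqrt{c(u)}\le\sqrt{|H|M}$.

No edge leaving $R$ is uncovered, so all improving edges leaving $R$ end in $H$. Line~5 is therefore an ordinary minimum or maximum search for each $v\in R$, and so is line~1. Together they take $\tO(\sum_{v\in R}\sqrt{\deg v})=\tO(\sqrt{\hn m_R})$ queries.

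Now consider \textsc{Evaluate}. We claim that after iteration $i$ it has returned $\bot$ or holds $\theta=\theta_i(v)$. This is clear for $i=0$. For $i\ge1$, every $y_e\ne*$ is the true value of an edge of level $i$. By Lemma~\ref{lm:sample}, every improving edge of level $i$ has $y_e\ne*$. The claim follows.

It remains to give the budgeted procedure for the values $y_e$ that line~4 needs. It queries $e$. From $\theta=\theta_{i-1}(v)$ and the tables, it learns the level of $e$, whether $u\in H$, and, if the level is $i$, whether $e$ is uncovered. When it needs $x_u$, it uses a query if $u$ is a sink, the table if $u\in H$, and $A$ with its own budget otherwise. The last case occurs only for uncovered edges. So the overhead is at most $\kappa+2$, and we may take the cost to be $1+c(u)$ for an uncovered edge and $1$ for any other edge.

By Lemma~\ref{lm:min}, \textsc{Evaluate} is a budgeted procedure with overhead $\tO(\kappa)$ and costs
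\[
c'(v)=\deg v+\sum_{(v,u)\text{ uncovered}}c(u).
\]
In $\sum_vc'(v)$, each $c(u)$ appears $O(p^{-1}\log m)$ times by Lemma~\ref{lm:sample}. \qed
\end{proof}

\subsection{The complete algorithm}

\begin{theorem}\label{th:upper}
For every fixed $d\ge2$, the DP problem on DAGs of depth at most $d$ can be solved with error probability at most $1/m$ and with
\[
O\bigl(\sqrt m\,\hn^{1/2-2^{1-d}}\log^{O(d)}m\bigr)
\]
quantum queries.
\end{theorem}
\begin{proof}
Lemma~\ref{lm:min} gives a budgeted procedure for $f_1$ with overhead $\tO(1)$ and costs $\deg v$. Its total cost is $M_1=m$. For $t=2,\dots,d-1$, apply Lemma~\ref{lm:layer} with $p_t=\hn^{-2^{t-d}}$. By induction, the procedure for $f_t$ has total cost
\[
M_t=\tO\Bigl(\frac{m}{p_2\cdots p_t}\Bigr)=\tO\bigl(m\,\hn^{2^{t+1-d}-2^{2-d}}\bigr).
\]
Hence $p_t\hn(m+M_{t-1})=\tO(m\,\hn^{1-2^{2-d}})$ for every $t$, and each call of \textsc{Prepare} is within the claimed bound.

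Finally, compute $f_d(s)$ by applying Lemma~\ref{lm:min} and doubling to all edges of $s$. Their heads are distinct, so their total cost is at most $m+M_{d-1}=\tO(m\,\hn^{1-2^{2-d}})$.

Each layer contributes a fixed power of $\log m$, and all steps succeed with high probability. We stop the algorithm if it exceeds the stated number of queries. \qed
\end{proof}

\begin{remark}
Suppose $\Sigma$ is a range of integers of polylogarithmic length, the maps $\phi_e$ can be evaluated in polylogarithmic time, and classical tables can be read in superposition. Then the time is $\tO(\hn+\sqrt m\,\hn^{1/2-2^{1-d}})$ as well. The endpoint of $I_e$ is found by binary search, and $J_u$ is stored as two endpoints. In Lemma~\ref{lm:min} the random order is replaced by binary search, first over $\Sigma$ and then over the indices. The resulting candidate is confirmed by $A$ and the test, as before.
\end{remark}

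Without a bound on the depth, only the logarithm in \cite{ks22} can be saved. This follows directly from known results.

\begin{proposition}\label{pr:any}
For unrestricted depth and $m\ge\hn$, the bounded-error query complexity of the DP problem is $\Theta(\sqrt{\hn m})$.
\end{proposition}
\begin{proof}
For a function $F$ on a finite set of strings, let $\gamma(F)$ be the least possible value of $\max_x\max\{\sum_j\|a_{x,j}\|^2,\sum_j\|b_{x,j}\|^2\}$ over vectors that satisfy $\sum_{j:x_j\ne y_j}\langle a_{x,j},b_{y,j}\rangle=[F(x)\ne F(y)]$ for all $x,y$. Then $Q(F)=\Theta(\gamma(F))$ \cite{lmrss11}. Taking a direct sum of solutions, with orthogonal subspaces for different values $z$ of $F$, gives
\[
\gamma((F,F'))\le\gamma(F)+\max_z\gamma(F'|_{F^{-1}(z)}).
\]

Beigi and Taghavi \cite{bt20} simulate with $O(\sqrt{Tk})$ quantum queries any decision tree of depth $T$ in which the outgoing branch can be guessed with at most $k$ mistakes. A branch may stand for a set of answers. Depth-first search reads $m$ edges, and the guess ``the head is a sink or is already visited'' fails at most $\hn$ times. So a topological order of $\hV$ takes $O(\sqrt{\hn m})$ queries. Given the order and the values of all later vertices, $f(v)$ takes $O(\sqrt{\deg v})$ queries. The displayed inequality bounds the total by $O(\sqrt{\hn m}+\sum_v\sqrt{\deg v})=O(\sqrt{\hn m})$.

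For the lower bound, take the parity of $\Theta(\hn)$ disjoint ORs of $\Theta(m/\hn)$ bits each. Parity has linear-size circuits and linear query complexity \cite{bbcmw01}, so composition gives $\Omega(\sqrt{\hn m})$. \qed
\end{proof}

\section{Lower Bounds for Boolean Circuits with Shared Inputs}\label{sec:lower}

\subsection{A hard DNF of quadratic size}

The \emph{size} of a DNF or CNF is its number of occurrences of variables.

\begin{theorem}\label{th:dnf}
Fix $\varepsilon\in(0,1)$. For every real $K\ge1$ there is a monotone DNF with at most $K$ variables, size at most $K^2$, and quantum query complexity $\Omega(K^{1-\varepsilon})$. The same holds for CNFs.
\end{theorem}

We place an orthogonal-array constraint on each set of an expanding set system. Adversary matrices for such constraints are due to Belovs and \v{S}palek \cite{bs13} and Belovs and Rosmanis \cite{br14}, who work over large alphabets. To keep the DNF small, we use a binary array of constant strength. The adversary coefficients must then vanish as soon as a constant number of the variables of a constraint are involved. Lemma~\ref{lm:closure} supplies such coefficients.

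Fix an integer $k\ge3$ and let $N$ be large. Let $w$ be the power of two with $4\log_2N\le w<8\log_2N$. Put $r=\lfloor N^{1-3/k}/w^2\rfloor$ and $T=\lfloor r/2\rfloor$. We take $k>3$, so that $T\ge1$.

\begin{lemma}\label{lm:exp}
There are $w$-element sets $S_1,\dots,S_{N^2}\subseteq[N]$ such that $|\bigcup_{i\in I}S_i|\ge(w-k)|I|$ whenever $|I|\le r$.
\end{lemma}
\begin{proof}
Draw the sets independently and uniformly, one element at a time. Fix $I$ of size $a$, where $1\le a\le r$. Whatever the earlier draws were, each of the $wa$ draws for $I$ repeats one of them with probability at most $w(a-1)/(N-w)\le wa/N$. So at least $ka$ repetitions occur with probability at most
\[
\binom{wa}{ka}\Bigl(\frac{wa}{N}\Bigr)^{ka}\le\Bigl(\frac{w^2r}{N}\Bigr)^{ka}\le N^{-3a}.
\]
There are at most $N^{2a}$ choices of $I$, and $\sum_{a\ge1}N^{-a}<1$. \qed
\end{proof}

The next lemma is a fractional version of the closure operation on expanders used in proof complexity \cite{ar01}. An ordinary closure can change greatly when one element is added. We prevent this by a quadratic regularizer and the standard stability argument for strongly convex minimization \cite{be02}.

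\begin{lemma}\label{lm:closure}
There are vectors $z(S)\in[0,1]^{N^2}$, for $S\subseteq[N]$ with $|S|\le T$, such that
\begin{enumerate}
\item[(a)] $z(\emptyset)=0$;
\item[(b)] $z_i(S)=1$ whenever $|S\cap S_i|\ge k+2$;
\item[(c)] $\|z(S)-z(S\cup\{j\})\|_2\le1$ whenever $|S|<T$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\mu_j(z)=\max\{z_i:j\in S_i\}$, where the empty maximum is $0$. Define
\[
F_S(z)=\sum_{j\notin S}\mu_j(z)-(w-k-1)\sum_iz_i+\frac12\|z\|_2^2 .
\]
Call $z\in[0,1]^{N^2}$ \emph{feasible} if it has at most $r$ non-zero coordinates. The feasible set is compact. Let $z(S)$ be a minimizer of $F_S$ on it.

Let $I$ be the support of $z(S)$, and let $U=\bigcup_{i\in I}S_i$. Decrease all coordinates in $I$ by a small $\eta>0$. The first term of $F_S$ decreases by $\eta|U\setminus S|$, the second increases by $\eta(w-k-1)|I|$, and the third does not increase. By minimality and Lemma~\ref{lm:exp},
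\[
(w-k-1)|I|\ge|U\setminus S|\ge(w-k)|I|-|S|.
\]
So $z(S)$ has at most $|S|$ non-zero coordinates. This proves (a).

For (b), suppose $|S\cap S_i|\ge k+2$ and $z_i(S)=1-\eta$ with $\eta>0$. Raising this coordinate to $1$ keeps the vector feasible, since $T+1\le r$. It changes $F_S$ by at most
\[
\eta(w-k-2)-\eta(w-k-1)+\eta-\eta^2/2<0,
\]
a contradiction.

For (c), let $j\notin S$, $S'=S\cup\{j\}$, $z=z(S)$ and $z'=z(S')$. The two supports together have at most $2T\le r$ elements, so the whole segment from $z$ to $z'$ is feasible. On this segment, $F_S$ and $F_{S'}$ are $1$-strongly convex and are minimized at $z$ and $z'$ respectively. Hence
\[
F_S(z')-F_S(z)\ge\tfrac12\|z-z'\|_2^2,\qquad F_{S'}(z)-F_{S'}(z')\ge\tfrac12\|z-z'\|_2^2 .
\]
Adding these and using $F_S-F_{S'}=\mu_j$ gives $\|z-z'\|_2^2\le\mu_j(z')-\mu_j(z)\le\|z-z'\|_2$. \qed
\end{proof}

Let $P\subseteq\{0,1\}^w$ consist of the words $(\mathrm{Tr}\,\pi(a))_{a\in\mathbb F_w}$, where $\pi$ is a polynomial over $\mathbb F_w$ of degree less than $2k+4$ and $\mathrm{Tr}$ is the trace to $\mathbb F_2$. Then $|P|\le w^{2k+4}$. The map from polynomials to words is $\mathbb F_2$-linear, so a uniform polynomial gives a uniform word. Therefore any $2k+4$ coordinates of a uniform word of $P$ are independent uniform bits.

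Let $X_i$ be the set of $x\in\{0,1\}^N$ whose restriction to $S_i$, read in increasing order, lies in $P$. Let $g$ be the indicator function of $\bigcup_iX_i$. It has a DNF of size at most $N^2w^{2k+5}$. It equals $1$ on at most a fraction $N^2|P|2^{-w}\le1/2$ of all inputs.

\begin{lemma}\label{lm:adv}
$Q(g)=\Omega(T)$.
\end{lemma}
\begin{proof}
Put $\alpha_i(S)=(1-|S|/T)(1-z_i(S))$ if $|S|\le T$, and $\alpha_i(S)=0$ otherwise. By Lemma~\ref{lm:closure}, we have $\alpha_i(\emptyset)=1$, and $\alpha_i(S)=0$ when $|S\cap S_i|\ge k+2$. Since the vectors have $N^2$ coordinates, all $S$ and $j$ satisfy
\begin{equation}\label{eq:lip}
\|\alpha(S)-\alpha(S\triangle\{j\})\|_2\le1+N/T\le2N/T.
\end{equation}

We first build a matrix whose rows are the pairs $(i,x)$ with $x\in X_i$ and whose columns are all $y\in\{0,1\}^N$. Let $\chi_S(x)=(-1)^{\sum_{j\in S}x_j}$. Let $v_S$ be the vector with entries $2^{-N/2}\chi_S(y)$; these vectors are orthonormal. Let $u_{i,S}$ have entry $|X_i|^{-1/2}\chi_S(x)$ at $(i,x)$, and entry $0$ at $(i',x)$ for $i'\ne i$.

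Call $(i,S)$ \emph{small} if $|S\cap S_i|\le k+2$. The vectors $u_{i,S}$ of small pairs are orthonormal. Indeed, let $(i,S)$ and $(i,S')$ be distinct small pairs. Then $S\triangle S'$ either has an element outside $S_i$, or is a non-empty subset of $S_i$ of size at most $2k+4$. In both cases $\chi_{S\triangle S'}$ has mean zero on $X_i$. Consequently, if $\beta_i(S)$ vanishes on all pairs that are not small, then
\begin{equation}\label{eq:norm}
B(\beta):=\sum_{i,S}\beta_i(S)\,u_{i,S}v_S^{\top}\quad\text{has norm}\quad\max_S\|\beta(S)\|_2 .
\end{equation}

Let $B=B(\alpha)$, and obtain $B_j$ by zeroing the entries with $x_j=y_j$. This multiplies each entry by $(1-\chi_{\{j\}}(x)\chi_{\{j\}}(y))/2$. So $B_j=B(\beta)$, where $\beta(S)=(\alpha(S)-\alpha(S\triangle\{j\}))/2$. This $\beta$ is supported on small pairs, and (\ref{eq:lip}) and (\ref{eq:norm}) give $\|B_j\|\le N/T$.

All the sets $X_i$ have the same size. So $u=N^{-1}\sum_iu_{i,\emptyset}$ is the uniform unit vector, and orthonormality gives $u^\top B=Nv_\emptyset^\top$. Let $B'$ be $B$ without the columns where $g(y)=1$. At least half of the columns remain, so $\|u^\top B'\|_2\ge N/\sqrt2$.

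Finally, for each $x\in g^{-1}(1)$, replace the $\nu$ rows of the form $(i,x)$ by their sum divided by $\sqrt\nu$. The result is $\Gamma=WB'$, where $W$ has orthonormal rows and $W^\top Wu=u$. Thus $\|\Gamma\|\ge\|(Wu)^\top\Gamma\|_2=\|u^\top B'\|_2\ge N/\sqrt2$. The matrix $\Gamma_j$ is a submatrix of $WB_j$, so $\|\Gamma_j\|\le N/T$. The adversary bound gives $Q(g)=\Omega(T)$. \qed
\end{proof}

\begin{proof}[of Theorem~\ref{th:dnf}]
For bounded $K$, take a single variable. Otherwise take $k=\lceil9/\varepsilon\rceil$ and $N=\lfloor K^{1-\varepsilon/3}\rfloor$. In the DNF for $g$, replace each literal $\neg x_j$ by a new variable $x'_j$. This makes it monotone. It does not decrease the query complexity, since one may set $x'_j=\neg x_j$. There are at most $2N\le K$ variables, the size is at most $N^2w^{2k+5}\le K^2$, and $T=\Omega(K^{1-\varepsilon})$. Exchanging AND and OR gives the CNF. \qed
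\end{proof}

\subsection{Circuits of every depth}

We compose these formulas and merge adjacent gates of the same kind, as in \cite{ckk12}.

\begin{theorem}\label{th:lower}
Fix $d\ge2$ and $\varepsilon\in(0,1)$. On DAGs with at most $\hn$ non-sinks, at most $m$ edges and depth at most $d$, the DP problem requires
\begin{align*}
&\Omega\bigl(\sqrt m\,\hn^{1/2-2^{1-d}-\varepsilon}\bigr)\text{ queries}&&\text{if }m\ge\hn^{3/2},\\
&\Omega\bigl(\sqrt m\,\hn^{1/2-2^{-\lceil d/2\rceil}-\varepsilon}\bigr)\text{ queries}&&\text{if }m\ge\hn.
\end{align*}
This holds even for a known monotone AND-OR circuit.
\end{theorem}
\begin{proof}
It suffices to build a circuit with at most $d\hn$ gates and $dm$ edges, because we can first divide $\hn$ and $m$ by $d$. Let $\ell=d-2$. Take reals $K_1,\dots,K_\ell\ge1$, put $q_0=1$ and $q_t=K_1\cdots K_t$, and suppose that
\begin{equation}\label{eq:cond}
q_{t-1}K_t^2\le\hn\quad(1\le t\le\ell),\qquad q_{t-1}K_t^2K_{t+1}^2\le m\quad(1\le t<\ell).
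\end{equation}
In particular $q_\ell\le\hn$. Let $g_t$ be the formula of Theorem~\ref{th:dnf} for $K_t$, taken as a DNF for odd $t$ and as a CNF for even $t$. Put
\[
a=\lfloor\min\{\hn/q_\ell,\ m/\hn\}\rfloor\ge1,\qquad b=\lfloor m/(aq_\ell)\rfloor\ge1 .
\]
Let $g_{\ell+1}$ be the read-once formula of depth two, with top fan-in $a$ and bottom fan-in $b$, that continues the alternation. Since $ab\ge m/(2q_\ell)$, composition gives
\[
Q(g_1\circ\dots\circ g_{\ell+1})=\Omega\bigl(q_\ell^{1-\varepsilon}\sqrt{ab}\bigr)=\Omega\bigl(\sqrt{mq_\ell}\;\hn^{-\varepsilon}\bigr).
\]

There are at most $q_{t-1}$ copies of $g_t$. The top gate of $g_{t+1}$ is of the same kind as the bottom gates of $g_t$. We therefore remove it, and connect each gate that read it directly to its inputs. What remains is a root and the layers $1,\dots,\ell+1$, where layer $t$ consists of the bottom gates of the copies of $g_t$. The depth is $\ell+2=d$.

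For $t\le\ell$, layer $t$ has at most $q_{t-1}K_t^2\le\hn$ gates. Layer $\ell+1$ has at most $q_\ell a\le\hn$ gates. The root has at most $\hn\le m$ edges. For $1\le t<\ell$, at most $q_{t-1}K_t^2K_{t+1}^2\le m$ edges leave layer $t$. At most $\hn a\le m$ edges enter layer $\ell+1$, and at most $q_\ell ab\le m$ leave it. So the circuit has the required size.

If $m\ge\hn^{3/2}$, take $K_t=\hn^{2^{-t}}$. Then $q_{t-1}K_t^2=\hn$ and $K_{t+1}^2\le\sqrt{\hn}$, so (\ref{eq:cond}) holds, and $q_\ell=\hn^{1-2^{2-d}}$.

For any $m\ge\hn$, take $K_{2j-1}=\hn^{2^{-j}}$ and $K_{2j}=1$. Both left-hand sides in (\ref{eq:cond}) are then at most $\hn$, and $q_\ell=\hn^{1-2^{1-\lceil d/2\rceil}}$. \qed
\end{proof}

If $m\le\hn^2$, the bounds also hold for unknown graphs with $O(\hn)$ vertices in total. In that case $b=O(\hn)$. Keep only $b$ sinks of value $0$ and $b$ sinks of value $1$. Let the $j$-th edge of a bottom gate lead to the $j$-th sink whose value equals the corresponding input bit.

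\begin{corollary}\label{cr:lc}
For fixed $d\ge2$ and $\varepsilon\in(0,1)$, some monotone depth-$d$ circuit with $n$ inputs and $O(n)$ gates has quantum query complexity $\Omega(n^{1-2^{-d}-\varepsilon})$. In particular, some DNF with $O(n)$ terms requires $\Omega(n^{3/4-\varepsilon})$ queries.
\end{corollary}
\begin{proof}
Use the same construction with $\ell=d-1$ and $K_t=n^{2^{-t}}$, but let $g_{\ell+1}$ be a single gate on $\lfloor n/q_\ell\rfloor$ variables, merged into layer $\ell$. The depth is $d$, there are at most $n$ inputs, and each layer has at most $n$ gates. The complexity is $\Omega(\sqrt{nq_\ell}\,n^{-\varepsilon})$, where $q_\ell=n^{1-2^{1-d}}$. \qed
\end{proof}

\section{The Shortest and Longest Path Problems with a Bounded Number of Edges}\label{sec:paths}

Consider a directed graph with $n$ vertices, $m$ edges and integer weights $w(e)$ from a known finite range. For DAGs, the algorithms of \cite{ks22} compute path lengths with $O(\sqrt{nm}\log n)$ queries. For one pair of vertices $s\ne s'$ and a bounded number of edges, Theorem~\ref{th:upper} gives a polynomial improvement.

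\begin{corollary}
For fixed $d\ge2$, each of the following can be computed with $\tO(\sqrt m\,n^{1/2-2^{1-d}})$ queries and error probability at most $1/m$:
\begin{enumerate}
\item[(a)] the weight of the shortest, or of the longest, path from $s$ to $s'$ in a DAG of depth at most $d$;
\item[(b)] the least weight of a path from $s$ to $s'$ with at most $d$ edges, in any directed graph with non-negative weights.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $\Sigma$ consist of $\pm\infty$ and an interval of integers that contains all sums of at most $d$ weights. Let $\phi_e$ fix $\pm\infty$ and send an integer $a$ to $a+w(e)$, truncated to the interval. This map is non-decreasing. Treat $s'$ as a sink of value $0$.

For shortest paths, use $\min$ at every vertex and give the other sinks the value $+\infty$. For longest paths, use $\max$ and $-\infty$. Then $f(s)$ is the answer to (a).

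For (b), the answer is $f_d(s)$ with the settings for shortest paths. The algorithm of Theorem~\ref{th:upper} computes $f_d(s)$ without using acyclicity. \qed
\end{proof}

\end{document}
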